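# Legendrian rational tangles, solid-torus links and two-bridge links

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ng and Traynor computed polynomial invariants of flyped rational links in $J^1(S^1)$. These depend only on the parities of the numbers of flypes. We classify their links, and all connect sums of them, up to Legendrian isotopy. In particular, their knots $\mathcal L_{2,3}$ and $\mathcal L_{4,1}$, which have isomorphic DGAs, are not isotopic. The proof classifies all non-stabilized Legendrian rational tangles. It also classifies all non-stabilized Legendrian two-bridge links in $S^3$.

## 1. Introduction

### Known results

Traynor [Tr] and Ng–Traynor [NT] computed polynomials for the rational solid-torus links $(2h_n,v_{n-1},2h_{n-1}^{p_{n-1}},\dots,v_1,2h_1^{p_1})$, where $p_i$ counts horizontal flypes. The polynomials depend only on the $p_i$ modulo 2. Ng and Traynor also separated some of the connect sums $\mathcal L_{j_1,j_2}=(2,1,j_1)\#(2,1,j_2)$. They observed that $\mathcal L_{2,3}$ and $\mathcal L_{4,1}$ have isomorphic DGAs, as do $\mathcal L_{2,6}$ and $\mathcal L_{4,4}$, and left open whether these pairs are isotopic. Schneider [Sc] later obtained a partial classification of flyped rational tangles relative to the boundary, with no parity restriction.

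Among two-bridge knots in $S^3$, classifications are known for torus knots and the figure-eight [EH], and for twist knots [ENV]. There are classification results for some individual small knots [DP2, PS], and an algorithm that compares any two given Legendrian knots [DP1]. Ng computed the maximal Thurston–Bennequin number [Ng]. For certain families, lower bounds on the number of representatives are due to Ozsváth–Stipsicz [OS] and Földvári [Fo]. Recently Földvári and Vértesi [FV] gave upper bounds for the double twist knots $K(4,m)$.

### New results

Consider fronts of tangles with two ends on the left and two on the right. Juxtaposition denotes horizontal concatenation, and $\sigma$ is a single crossing. Let $H(T)$ be the reflection of $T$ in a horizontal line. Let $V(T)$ be $T$ with one vertical twist added: its two lower ends turn downward through cusps, cross once beneath $T$, and leave on the opposite sides.

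The link $(c_n,v_{n-1},c_{n-1}^{p_{n-1}},\dots,v_1,c_1^{p_1})$ of [NT] is the closure in $J^1(S^1)$ of $T_1$, where
$$T_n=\sigma^{c_n},\qquad T_i=\sigma^{p_i}\,H^{p_i}\big(V^{v_i}(T_{i+1})\big)\,\sigma^{c_i-p_i}.\tag{1}$$
Define *bubbles* recursively as the formal expressions $V(\sigma^c)$ with $c\ge1$, and $V(\sigma^aU\sigma^b)$ with $U$ a bubble and $a,b\ge0$.

**Theorem A.**

1. Consider closures of tangles $U_1\sigma^{j_1}\cdots U_r\sigma^{j_r}$, where $r\geq1$, the $U_i$ are bubbles and $j_i\ge0$. Two such closures are Legendrian isotopic if and only if their sequences $(U_i,j_i)$ agree up to cyclic permutation. If components are labelled or oriented, the permutation must also match these data.
2. For $n\ge2$, two flyped versions $p,p'$ of $(2h_n,v_{n-1},\dots,v_1,2h_1)$ are Legendrian isotopic as ordered links if and only if $p_1\equiv p_1'\pmod 2$ and $p_i=p_i'$ for all $i\ge2$.
3. As unordered links, $\mathcal L_{j_1,j_2}$ and $\mathcal L_{k_1,k_2}$ are Legendrian isotopic if and only if $\{j_1,j_2\}=\{k_1,k_2\}$.

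Part 1 covers all rational links, rational knots and connect sums in [NT, §§4–5], apart from the closures of $\sigma^j$. For $h_1\geq 1$, part 2 gives exactly $2\prod_{i=2}^{n-1}(2h_i+1)$ classes, whereas the polynomials take at most $2^{n-1}$ values. Part 3 answers the question of Ng and Traynor.

Write $[a_1,\dots,a_k]=a_1-1/(a_2-\cdots-1/a_k)$. We consider integer vectors with $0\le m_i\le a_i$, and the following move.

> **(M)** If $1<i<k$, $a_i=2$ and $m_i\in\{0,2\}$, replace $(m_{i-1},m_i,m_{i+1})$ by $(m_{i-1}\pm1,\ 2-m_i,\ m_{i+1}\mp1)$, provided the entries stay in range. Entries that the vector does not record are ignored.

**Theorem B.** Let $\rho=[a_1,\dots,a_k]$ with $a_1\ge1$ and $a_i\ge2$ for $i\ge2$. Consider the rational tangle with Conway fraction $1+\rho$, or the one with fraction $1-1/\rho$. Its non-stabilized Legendrian representatives, up to isotopy relative to the boundary, correspond bijectively to the vectors $(m_1,\dots,m_{k-1})$ modulo (M). Each of the remaining fractions, $1$ and $\infty$, has exactly one such representative.

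**Theorem C.** Let $K$ be the two-bridge link with fraction $[a_1,\dots,a_k]$, all $a_i\ge2$, where $[n]$ is the right-handed $(2,n)$ torus link. The non-stabilized unoriented Legendrian representatives of $K$ in the standard $S^3$ correspond bijectively to the vectors $(m_2,\dots,m_{k-1})$ modulo:

- the move (M);
- the involution replacing every $m_i$ by $a_i-m_i$;
- if $(a_i)$ is a palindrome, the map $m\mapsto m'$, where $m_i'=a_i-m_{k+1-i}$ if $k$ and $i$ are both even, and $m'_i=m_{k+1-i}$ otherwise.

If $K$ is a knot, all of these have maximal $tb$. So every Legendrian two-bridge knot destabilizes to one of maximal $tb$.

For example, $[3,2,2]$ has two classes, which are Chekanov's knots. For $[a,2,2,2]$ the vector $(1,1)$ forms one class and the other eight vectors form another. Thus $K(4,m)=[m+1,2,2,2]$, $m\ge2$, has exactly two unoriented representatives of maximal $tb$; the bound in [FV] is six. If $a_2,\dots,a_{k-1}\ge3$ and $(a_i)$ is not a palindrome, there are $\lceil\frac12\prod_{i=2}^{k-1}(a_i+1)\rceil$ classes.

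We do not determine when stabilizations of these representatives become isotopic.

The use of convex four-punctured spheres comes from [ENV], and separating disks were used in [Sc]. Moving a surface through a sequence of convex positions is Honda's state traversal [Ho2]. Commutation of disjoint bypasses is a basic relation in the contact category [HT]. The new step is Theorem 8, which determines every way of removing a layer from a non-stabilized rational tangle.

## 2. A calculus of words

### Tools

Contact structures are tight and cooriented. In the presence of a Legendrian 1-manifold $\Lambda$, a surface is called *convex* if it has a transverse contact vector field that is tangent to $\Lambda$ near the surface. Its *marked points*, where it meets $\Lambda$, then lie on the dividing set $\Gamma$. We orient $\Gamma$ positively transverse to the contact planes.

Removing a standard neighbourhood of $\Lambda$ gives an ordinary convex surface with Legendrian boundary, so the usual theory applies, as in [ENV, EV]. Bypasses are always disjoint from $\Lambda$. We use the following results.

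**(F1)** [Gi, Ho1] A surface that is closed, or has Legendrian boundary with nonpositive twisting, can be made convex by a $C^0$-small isotopy. Any foliation divided by $\Gamma$ can be realized by a small isotopy through convex surfaces. In particular, non-isolating systems of curves can be made Legendrian.

**(F2)** [Ho1, Ho2] Pushing a convex surface across a bypass changes it only near the bypass. The resulting layer is determined by the isotopy class of the attaching arc. It is an invariant collar if the bypass is trivial.

Here is one way to attach a bypass. Let a convex annulus with Legendrian boundary meet the surface along one boundary circle. Suppose its dividing set consists of one arc parallel to that circle, together with arcs crossing the annulus. Pushing the surface across a neighbourhood of the annulus and rounding edges is a bypass attachment. The other boundary circle lies on the new surface.

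**(F3)** (Isotopy discretization [Co, Ho2].) Two convex surfaces that are isotopic through surfaces transverse to $\Lambda$ are related by finitely many bypass attachments and isotopies through convex surfaces. Boundaries, if present, are kept on Legendrian rulings.

**(F4)** [EV, §3] Let $D$ be a convex disk with one dividing arc. Consider a bypass whose attaching arc has its middle point between its endpoints along $\Gamma$. Let the two intervals between these points contain $k$ and $l$ marked points. Then the bypass layer $D\times[0,1]$ is the cusp-free front in which $k$ parallel strands cross $l$ parallel strands.

**(F5)** [El, EF] In the standard $S^3$, and in a tight ball relative to its boundary, classification up to contactomorphism agrees with classification up to Legendrian isotopy (see also [EV, §2]). An unknotted Legendrian arc in a tight ball with convex boundary is a stabilization of a unique *standard arc*, whose closure has $tb=-1$. The numbers of positive and negative stabilizations are determined by $tb$ and the rotation number of the closure. A cusp-free arc and a single cusp are both standard.

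### Tangles and layers

A *tangle* is a tight ball with convex boundary, containing two Legendrian arcs that form a rational tangle. Its endpoints are numbered by $\mathbb Z/4$ in cyclic order along the circle $\Gamma$. We write $\cong$ for contactomorphism preserving the arcs and the numbering, up to invariant collars.

An orientation-preserving diffeomorphism of the sphere that preserves the oriented circle $\Gamma$ and each marked point is isotopic to the identity through such maps. So, by (F1), an isomorphism can be normalized on the boundary. Gluing along numbered spheres is therefore well defined. By (F5), isomorphic tangles in the same ball are Legendrian isotopic relative to the boundary.

A *layer* is a tight $S^2\times[0,1]$ with convex boundary and four Legendrian strands that are smoothly a product. For $i\in\mathbb Z/4$, the *letter* $s_i$ is the layer obtained from an invariant one by inserting a front crossing between positions $i$ and $i+1$.

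Words are read from outside to inside, and $uT$ is the tangle $T$ surrounded by the word $u$. In $s_i$, the strand moving from position $i$ to position $i+1$ *passes* the other strand. The parity of $s_i$ is that of $i$, and $\bar s_i=s_{i+2}$. **The symbols $x,y$ always denote letters of opposite parity.**

Let $O_i$ be the boundary connected sum of two standard arcs, joining $i$ to $i+1$ and $i+2$ to $i+3$. It depends only on the parity of $i$. We put $O_{s_i}=O_i$.

Let $I$ and $J$ be disjoint sets of consecutive strands, with $I$ immediately before $J$. The *block* with *rectangle* $I\times J$ is the word in which each strand of $I$ passes each strand of $J$ once. It is empty if $I$ or $J$ is empty. Otherwise it has one of these forms:

| sizes of $I,J$ | $1,1$ | $1,2$ or $2,1$ | $2,2$ | $1,3$ or $3,1$ |
|---|---|---|---|---|
| block | $x$ | $xy$ | $xy\bar yx$ | $xy\bar x$ |

**Lemma 1.** Let a bypass be attached to a convex four-marked sphere along $\alpha$. Let $I$ and $J$ be the marked points in the intervals of $\Gamma\setminus\alpha$ just before and just after the middle point of $\alpha$. Then its layer is the block with rectangle $I\times J$. Consequently every layer is a word.

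*Proof.* The two halves of $\alpha$ are chords of the two hemispheres. Once the three points are given, there are two choices of which half lies in which hemisphere. One choice disconnects $\Gamma$, contradicting tightness. For the other, apply (F4) to a disk neighbourhood of the two intervals. The last statement follows from (F3). ∎

Name the strands of a word by their outer endpoints. Let $n(a,b)$ be the number of times $a$ passes $b$.

**Lemma 2.** Delete all strands except $a$ and $b$, and join their inner ends by a standard arc. Oriented from $a$ to $b$, the result is the standard arc with $n(a,b)$ positive and $n(b,a)$ negative stabilizations. Hence the *passing numbers* $n(a,b)$ depend only on the layer.

*Proof.* Add the letters from the inside out. A letter that does not involve both strands becomes an invariant collar. A letter involving both puts a crossing next to the cusp of the standard arc. This lowers $tb$ by one and changes the rotation number by $\pm1$, according to which strand passes the other. Earlier stabilizations are local and are unaffected. Apply (F5). ∎

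The net displacement of the strand $a$ is $\sum_b\big(n(a,b)-n(b,a)\big)$. So the passing numbers also determine the numbering of the inner sphere.

Divide the strands into two pairs $A,B$ of neighbours. Let $S_A$ be the block in which the front strand of $A$ passes both strands of $B$. Let $Z_A$ be the block in which both strands of $B$ pass the rear strand of $A$. Each keeps the pairs together, reverses the order within $A$, and preserves the order within $B$. Up to commuting $y$ with $\bar y$, the block with rectangle $A\times B$ is $S_A^2=Z_B^2$.

**Lemma 3.** The following isomorphisms hold:
$$\text{(R0)}\ \ x\bar x\cong\bar xx,\qquad \text{(R1)}\ \ xyO_x\cong O_y,\qquad \text{(R2)}\ \ xyy\bar x\cong\bar x\bar y\bar yx.$$
Also $xyx\cong yxy$, and $xO_x$ is stabilized. A tangle is stabilized if and only if it is isomorphic to some $xy\bar xT$.

*Proof.* The crossings in (R0) have disjoint supports. The relation $xyx\cong yxy$ is the third Reidemeister move. The tangle $xO_x$ has a crossing next to a cusp, as in Lemma 2.

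For (R1), draw all four ends on one side. Then $O_1$ is two stacked cusps and $O_2$ is two nested cusps. The second Reidemeister move gives $s_1s_2O_1\cong O_2\cong s_3s_2O_1$. The other cases follow by renumbering.

For (R2), take $A=\{1,2\}$ and $B=\{3,4\}$. A circle meeting $\Gamma$ twice separates $A$ from $B$. The attaching arcs for $S_A,Z_A$ can be drawn on the side of $A$, and those for $S_B,Z_B$ on the side of $B$. Hence $S_AS_B\cong S_BS_A$ and $Z_BZ_A\cong Z_AZ_B$. In letters these read
$$s_2s_3\cdot s_3s_4\cong s_4s_1\cdot s_1s_2,\qquad s_2s_1\cdot s_1s_4\cong s_4s_3\cdot s_3s_2 .$$
Up to renumbering, these are all the cases of (R2).

Finally, the attaching arc of $xy\bar x$ can be drawn in a small disk about the single point forming $I$ or $J$. The layer is therefore an invariant one in which that strand has been replaced locally by an unknotted arc. By Lemma 2 this arc is stabilized once, with sign depending on whether the point forms $I$ or $J$. Every strand and both signs occur. ∎

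## 3. Combinatorics of words

An *expression* is a formal product $wO$, where $w$ is a word and $O\in\{O_1,O_2\}$. Let $\sim$ be the equivalence relation on expressions generated by (R0), (R1) and (R2).

A *run* is a maximal subword of letters of equal parity. An *alternating triple* is a subword $xyx$ or $xy\bar x$. An expression is *reduced* if it has no alternating triple and does not end in $xO_x$.

The relation $\sim$ preserves reducedness. Indeed, (R0) and (R2) preserve the sequence of parities. Moreover, each of $wO_y$ and $wxyO_x$ is reduced exactly when $w$ has no alternating triple and is either empty or ends with the parity of $x$.

**Lemma 4.** A non-reduced expression represents a stabilized tangle.

*Proof.* By Lemma 3 we need only treat a subword $\delta=xyx\cong yxy$. If it is followed by $x$ or $y$, move it inward using $\delta x\cong y\delta$ and $\delta y\cong x\delta$. If it is followed by $\bar x$, then $\delta\bar x\cong xy\bar x\cdot x$ gives a stabilization. The case of $\bar y$ is symmetric. If $\delta$ reaches $O$, then one of its two spellings ends in $xO_x$ or $yO_y$. ∎

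The smooth type of a tangle is given by the slope $\rho$ of the boundary of a disk separating its strands. Normalize slopes so that $\rho(O_1)=\infty$, $\rho(O_2)=0$, and odd letters add $1$ to $\rho$. Even letters are half twists of the same handedness, so they add $1$ to $-1/\rho$.

Call a reduced expression *minimal* if (R1) cannot shorten it. If its run lengths are $a_1,\dots,a_k$, this means that $a_i\ge2$ for all $i\ge2$. For $k\geq 1$ its slope is $[a_1,\dots,a_k]$ if the first run is odd, and $-1/[a_1,\dots,a_k]$ if the first run is even.

Such continued fraction expansions are unique. So the slope determines the run lengths and parities of a minimal expression, and slopes $0$ and $\infty$ occur only for the empty word. For a reduced expression $E$, let $\ell(E)$ be the number of letters in an equivalent minimal one.

Let $m_i$ be the number of letters in the $i$th run that belong to $\{s_1,s_2\}$.

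**Lemma 5.** Let $E$ be minimal, with run lengths $a_1,\dots,a_k$ and $k\ge1$. Every equivalent expression has the same first parity, and has run lengths
$$(a_1,\dots,a_k)\quad\text{or}\quad(a_1,\dots,a_{k-1},a_k+1,2,\dots,2,1).$$
Two reduced expressions of this slope are equivalent if and only if their vectors $(m_1,\dots,m_{k-1})$ are related by moves (M).

*Proof.* The listed patterns, in which the string of 2's may be empty, are closed under the three relations.

Neither (R0) nor (R1) changes the vector. The relation (R2) is centred at a run of length two that is neither first nor last, so it is never centred at the $k$th run. At a later run it leaves the vector unchanged. At an earlier run it performs (M).

Conversely, (R0) reorders each run freely. The letters of the last run can be changed freely, because
$$xO_y\sim x\bar xyO_x\sim\bar xxyO_x\sim\bar xO_y.$$
So the vector determines the class, and every move (M) is realized. ∎

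**Lemma 6.** Let $\beta_1,\dots,\beta_4$ be blocks, possibly empty. Suppose that $\beta_1\beta_2$ and $\beta_3\beta_4$ have the same passing numbers, and that $\beta_1\beta_2$ has no alternating triple. Then the two words are related by (R0) and (R2).

*Proof.* Regard the letters as the Coxeter generators of the affine symmetric group of type $\widetilde A_3$. A word is shortest for its group element exactly when no two lifts of strands to the universal cover of $\Gamma$ cross twice [BB, §8.3]. Equivalently, no pair has both $n(a,b)>0$ and $n(b,a)>0$.

We use the word property [BB, Theorem 3.3.1]. It says that two shortest words for the same element are related by commutations and braid moves, and that these moves turn any non-shortest word into one containing a square. Starting from $\beta_1\beta_2$, a braid move never becomes available, since commutations preserve the sequence of parities.

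*Case 1: $\beta_1\beta_2$ is shortest.* Then so is $\beta_3\beta_4$. The displacements agree, so the two words represent the same element. They are therefore related by (R0).

*Case 2: $\beta_1\beta_2$ is not shortest.* Then some run contains a letter twice. By the table of blocks, the last letter of $\beta_1$ equals the first letter of $\beta_2$.

Call the strands $a,b,c,d$, in their cyclic order between the two blocks, so that this letter exchanges $b$ and $c$. Put $A=\{a,b\}$ and $B=\{c,d\}$. The rectangles $R_i=I_i\times J_i$ of $\beta_1$ and $\beta_2$ satisfy
$$I_1,J_2\in\{\{c\},B\},\qquad J_1,I_2\in\{\{b\},A\}.$$
A rectangle meeting both $R_1$ and $R_2$ would meet $B\times B$, where $n$ vanishes. So $\beta_3,\beta_4$ have the rectangles $R_1,R_2$ in some order. If the order is unchanged, we are done. Suppose therefore that $\beta_3$ has rectangle $R_2$ and $\beta_4$ has rectangle $R_1$.

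If $\beta_1$ is a single letter, the outer cyclic order is $a,c,b,d$. No block with rectangle $R_2$ starts from this order. If $\beta_2$ is a single letter, the inner order is $a,c,b,d$, and no block with rectangle $R_1$ ends in it. Hence
$$\beta_1\in\{S_B,\ Z_A,\ S_B^2=Z_A^2\},\qquad \beta_2\in\{S_A,\ Z_B,\ S_A^2=Z_B^2\}.$$
Two of these nine pairs are impossible.

- For $(S_B,Z_B)$ the outer order is $c,a,b,d$, and $R_2=A\times\{c\}$. But $A$ is followed by $d$.
- For $(Z_A,S_A)$ the outer order is $a,c,d,b$, and $R_2=\{b\}\times B$. But $B$ is preceded by $a$.

In the other seven cases, the two blocks are powers of $S_B$ and $S_A$, or powers of $Z_A$ and $Z_B$. They commute by (R2). The commuted word is the product of the blocks with rectangles $R_2$ and $R_1$, which is $\beta_3\beta_4$. ∎

## 4. Classification of tangles

A *digging* pushes the boundary of a tangle $T$ inward across a bypass. A sequence of diggings has a word $u$, the product of its blocks, and a remainder $T^*$. These satisfy $T\cong uT^*$.

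Let $\Delta$ be a convex disk with Legendrian boundary that separates the two strands. Suppose it has $N$ dividing arcs. Choose nested curves $\partial\Delta=c_0,c_1,\dots,c_{N-1}$ so that each successive annulus contains one outermost dividing arc of the remaining disk, while all its other dividing arcs cross it. This system is non-isolating, so we may make it Legendrian.

By (F2), these annuli give $N-1$ successive diggings, which we call a *peeling* of $\Delta$. A peeling takes place in an arbitrarily small neighbourhood of $\Delta$. Its remainder has a separating disk with one dividing arc. By (F5), the remainder is $O_1$ or $O_2$, possibly with stabilized strands.

**Lemma 7.** Every non-stabilized tangle is isomorphic to a reduced expression.

*Proof.* Peel a separating disk. The remainder is not stabilized, so it is $O_1$ or $O_2$. The resulting expression is reduced by Lemma 4. ∎

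**Theorem 8 (Factorization).** Let $E$ be a reduced expression. Suppose $E\cong uT'$ for a word $u$ and a tangle $T'$. Then there is an expression $E'$ with $T'\cong E'$ and $uE'\sim E$.

*Proof.* We induct on $\ell(E)$.

Suppose $\ell(E)=0$, so that $E\sim O$. The strands of $O$ are standard, so $O$ is not stabilized. Hence neither is $T'$, and Lemma 7 gives $T'\cong E'$. By Lemma 4, $uE'$ is reduced. It has the slope of $O$, so it shortens to $O$.

Now let $\ell(E)>0$. We may assume that $E=xE_1$ is minimal. If $zE'\sim E$ for a letter $z$, then shortening by (R1) shows that $\ell(E')=\ell(E)-1$. By induction it therefore suffices to treat the case where $u$ is a single letter $z$.

*Step 1: two bypasses in one ball.* The attaching arc of $s_i$ consists of a chord of one hemisphere cutting off the point $i$, and a chord of the other cutting off $i+1$. The hemispheres play the same roles for every $i$. So we can choose disjoint attaching arcs $\alpha$ for $x$ and $\alpha'$ for $z$, taking parallel copies if $x=z$.

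Choose a curve $c$ that bounds a separating disk, is transverse to $\Gamma$, and misses $\alpha\cup\alpha'$. It need not meet $\Gamma$ minimally. By (F1), arrange that $\alpha$ and $\alpha'$ are Legendrian, and that a thin annulus about $c$ is ruled by Legendrian copies of $c$.

The isomorphisms $xE_1\cong E\cong zT'$, together with Lemma 1, give two bypasses in this ball. One is a bypass $D$ along $\alpha$ with remainder $E_1$. The other is a bypass $D'$ along $\alpha'$ with remainder $T'$. They may intersect.

*Step 2: a chain of disks.* We claim there is a sequence
$$D,\ \Delta_0,\ \Delta_1,\ \dots,\ \Delta_t,\ D'$$
in which consecutive members are disjoint, and each $\Delta_j$ is a separating disk bounded by a ruling.

Removing a neighbourhood of $D$ does not change the smooth tangle, so there is such a disk $\Delta_0$ missing $D$. Likewise there is one, $\Delta'$, missing $D'$. We may take them transverse, with different boundaries.

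Surger $\Delta_0$ along an innermost disk of intersection in $\Delta'$, and push the result off to the side of that disk. This gives $\Delta_1$, bounded by a nearby ruling, disjoint from $\Delta_0$, and meeting $\Delta'$ in fewer circles. Repeating this proves the claim.

Make each $\Delta_j$ convex and choose a peeling $\pi_j$ of it. Take all neighbourhoods small enough that consecutive members of $D,\pi_0,\dots,\pi_t,D'$ have disjoint supports.

*Step 3: good sequences.* Call a sequence of diggings with word $v$ *good* if its remainder is isomorphic to an expression $E^*$ with $vE^*\sim E$. We must show that the single digging $D'$ is good. We use four facts.

(a) *An initial segment of a good sequence is good.* Absorb the remaining blocks into $E^*$.

(b) *Every sequence beginning with $D$ is good.* This is the inductive hypothesis for $E_1$.

(c) *Every continuation of a good peeling is good.* Its remainder $E^*$ is reduced and has slope $0$ or $\infty$, so the base case applies.

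(d) *Interchanging two consecutive diggings with disjoint supports preserves goodness.* Both orders remove the same layer and leave the same remainder. By Lemma 2, the two products of blocks have the same passing numbers. The first product is a subword of the reduced expression $vE^*$, so it has no alternating triple. By Lemma 6, the two products are related by (R0) and (R2).

*Step 4: propagation.* By (b), the sequence $(D,\pi_0)$ is good. By (d), so is $(\pi_0,D)$, and by (a), so is $\pi_0$.

If $\pi_j$ is good, then $(\pi_j,\pi_{j+1})$ is good by (c). Hence $(\pi_{j+1},\pi_j)$ is good by (d), and $\pi_{j+1}$ is good by (a). The same argument applied to $(\pi_t,D')$ shows that $D'$ is good. ∎

**Corollary 9.** Isomorphism classes of non-stabilized tangles correspond bijectively to $\sim$-classes of reduced expressions.

*Proof.* In view of Lemmas 3 and 7, two points remain.

First, a reduced $E$ is not stabilized. Otherwise $E\cong xy\bar xT'$, and Theorem 8 gives $E\sim xy\bar xE'$, which is not reduced.

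Second, suppose $E\cong wO$, with both expressions reduced. Theorem 8 gives $E\sim wE'$ with $E'\cong O$. The expression $E'$ is reduced and has the slope of $O$, so $E'\sim O$. Hence $E\sim wO$. ∎

Together with Lemma 5, this proves Theorem B once we know that the Conway fraction is $\rho+1$. This is part of the next lemma.

## 5. Solid-torus links

### From fronts to words

A front tangle lies in a box $[0,1]\times D^2$. On both end disks the dividing arc is vertical and oriented upward. We can therefore number the lower left, upper left, lower right and upper right ends by $1,2,3,4$. Then
$$\sigma T\cong s_1T,\qquad T\sigma\cong s_3T,$$
and $O_1$ is the front $\supset\,\subset$. Let $\tau$ add $1$ to all endpoint numbers, and hence to all indices in an expression.

**Lemma 10.** We have $V(T)\cong s_2s_4\,\tau(T)$ and $\sigma\cong O_2$. The Conway fraction is $\rho+1$. The reflection $H$ acts on expressions by exchanging $s_2$ and $s_4$.

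*Proof.* The region between the boxes of $V(T)$ and $T$ is a layer, hence a word. We find its passing numbers by Lemma 2, filling the inner box with a cusp-free arc or a single cusp.

- The strands $\{2,4\}$ give a cusp-free arc.
- The strands $\{1,3\}$ give a first Reidemeister loop.
- Each of $\{1,2\}$ and $\{3,4\}$ gives a single cusp.
- Each of $\{2,3\}$ and $\{4,1\}$ gives one zigzag.

The first four arcs are standard. So the word has two letters, which exchange $2$ with $3$ and $4$ with $1$. It is therefore $s_2s_4$. Following the strands shows that the end of $T$ numbered $i$ lies in position $i+1$.

The front $\sigma$ is smoothly isotopic to $V(O_1)\cong s_2s_4O_2$, which has slope $0$. The strands of $\sigma$ are standard, so $\sigma\cong O_2$ by Lemma 7.

The Conway fraction and $\rho+1$ are projective coordinates on slopes. They agree on $O_1$, $\sigma$ and $\sigma^2$, so they are equal.

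Finally, $H$ reverses the coorientation and renumbers the ends by $i\mapsto3-i$. It preserves front crossings and standard arcs. So it sends $s_i$ to $s_{2-i}$ and fixes $O_1$ and $O_2$. ∎

It follows that
$$V(\sigma^c)\cong s_2^{\,c}s_4\,O_1,\qquad V(\sigma^aU\sigma^b)\cong s_2^{\,a+1}s_4^{\,b+1}\,\tau(U).\tag{2}$$
So each bubble is given by a minimal expression whose first run is even and in which every run contains both letters of its parity. Conversely, every such expression is equivalent to that of a bubble. In particular, the reflection of a bubble is isomorphic to a bubble. Hence each $T_i$ in (1) with $i<n$ is isomorphic to some $\sigma^aU\sigma^b$.

**Lemma 11.** Let $Q=\sigma^aU\sigma^b$, where $U$ is a bubble.

1. The isomorphism class of $Q$ determines $a$, $b$ and the formal expression $U$.
2. Suppose a nontrivial bypass in $Q$ is attached to the left end disk. Then $a\ge1$, the disk sweeps out the front $\sigma$, and the remainder is $\sigma^{a-1}U\sigma^b$. The symmetric statement holds on the right.

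*Proof.* We have $Q\cong s_1^as_3^bU$. Every run after the first contains both letters, so (M) never applies. By Corollary 9 and Lemma 5, the first parity, the run lengths and $m_1,\dots,m_{k-1}$ are invariants. By (2), they determine $a$, $b$ and $U$.

For part 2, the attaching arc lies in the left disk. So the points $3$ and $4$ lie in the same interval of its complement in $\Gamma$, and the other two intervals lie in the disk. If the block of the bypass were empty, the bypass would thus be trivial on the disk. By Theorem 8, the block begins an expression equivalent to $s_1^as_3^bU$.

Suppose that $3,4\in I\cup J$. Then either the block is an alternating triple, or one of $I,J$ equals $\{3,4\}$. In the latter case the block begins with an even letter followed by an odd one. Both are impossible: equivalent expressions are reduced, and their first run is either odd or of length at least two.

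Hence $I=\{1\}$ and $J=\{2\}$, and the disk sweeps out $\sigma$ by (F4). The invariance of the run data gives $a\ge1$, and Lemma 5 identifies the remainder. ∎

### Meridian disks

Identify $J^1(S^1)$ with the interior of a standard solid torus $W$ whose boundary is ruled by Legendrian meridians, as in [EV]. A *cutting system* for a link $L\subset W$ is a nonempty family of disjoint meridian disks with three properties:

- each disk is bounded by a ruling;
- each disk meets $L$ twice;
- every complementary piece is a rational tangle whose fraction is neither an integer nor $\infty$.

Bubbles have fractions in $(0,1)$, so each link in Theorem A has an evident cutting system. The next lemma is standard topology, and we include a proof.

**Lemma 12.** Any two cutting systems $\mathbf D,\mathbf D'$ for $L$ are isotopic through cutting systems.

*Proof.* The exterior of the tangle in a piece is a handlebody, and the tangle has no local knots. Its punctured end disks are incompressible because the fraction is not $\infty$. Take the two systems transverse, with disjoint boundaries and as few circles of intersection as possible.

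Suppose a circle bounds an unpunctured subdisk in either system, and take an innermost such subdisk. By incompressibility, its boundary also bounds an unpunctured subdisk in the other system. An isotopy across the ball between the two reduces the intersection. Once-punctured subdisks are then excluded in the same way, using parity and the absence of local knots. So every circle encloses both punctures in both systems.

If a circle remains, take an outermost annulus $A'\subset\mathbf D'$, running from $\partial W$ to a circle $\gamma$. It lies in one piece of $\mathbf D$. There it cuts off a region $X$ disjoint from $L$, bounded by $A'$, an annulus $A\subset\mathbf D$, and an annulus in $\partial W$.

The annulus $A'$ is incompressible in the tangle exterior, so $\pi_1(X)$ injects into a free group. Hence $X$ is a solid torus. The curve $\gamma$ is a longitude of $X$, because it bounds a disk in the ball outside $X$. Pushing $A$ across $X$ removes $\gamma$, a contradiction. So the systems are disjoint.

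Finally, suppose a twice-punctured meridian disk splits a rational tangle of finite fraction. It lifts to an incompressible annulus in the double branched cover, which is a solid torus. This annulus is boundary parallel. Hence both summands are rational [Li], and one of them is integral.

It follows that $\mathbf D\cup\mathbf D'$ cuts each piece of either system into integral tangles and exactly one non-integral tangle. So between cyclically consecutive non-integral tangles there is exactly one disk of each system, and these two disks are parallel. ∎

### Proof of Theorem A

*Part 1.* Cyclic permutations are realized by rotating $S^1$.

For the converse, let $L$ be the closure of $U_1\sigma^{j_1}\cdots U_r\sigma^{j_r}$. Call a convex cutting system for $L$ *admissible* if its pieces, in cyclic order, are isomorphic to
$$\sigma^{a_i}U_i\sigma^{b_i},\qquad b_i+a_{i+1}=j_i\quad(i\in\mathbb Z/r).$$
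If $L$ is labelled or oriented, we also require that each $U_i$ carries its original labels and orientations. The evident system is admissible.

By Lemma 11(2), pushing one disk across a nontrivial bypass transfers one $\sigma$ from one side of that disk to the other. This preserves admissibility. So, by Lemma 12 and (F3), every convex cutting system for $L$ is admissible.

Suppose $L$ is Legendrian isotopic to the closure $L'$ of $U_1'\sigma^{j_1'}\cdots U'_{r'}\sigma^{j'_{r'}}$. Extend the isotopy to a compactly supported contact isotopy, and pull back the evident system of $L'$. The result is an admissible system for $L$ whose pieces are the $U_i'\sigma^{j_i'}$. So $r=r'$. After a cyclic shift, Lemma 11(1) gives $U_i=U_i'$, $a_i=0$ and $j_i=b_i=j_i'$.

*Part 2.* The link has a single bubble, namely $H^{p_1}(V^{v_1}(T_2))$. The components are ordered by their heights at the left edge of $T_1$. So the parity of $p_1$ records which component meets the upper left end of the bubble.

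By part 1, this parity and the class of the bubble are invariants. They determine the class of $T_2$. By Lemma 11(1) and formula (1), the class of $T_i$ determines $p_i$ and the class of $T_{i+1}$. So $p_2,\dots,p_{n-1}$ are invariants. Conversely, $p_1$ can be changed by $2$ by sliding two crossings around the circle.

*Part 3.* The link $\mathcal L_{j_1,j_2}$ is the closure of $U\sigma^{j_1}U\sigma^{j_2}$ with $U=V(\sigma^2)$. Apply part 1. ∎

## 6. Two-bridge links: proof of Theorem C

We use two topological facts [Sb, Ot]; see also [ST]. A nontrivial, non-split two-bridge link determines its sequence $(a_1,\dots,a_k)$, with all $a_i\ge2$, up to reversal. Its two-bridge sphere is unique up to an isotopy preserving the link, which may exchange the two sides.

A *closed expression* $O'wO$ is the Legendrian link obtained by capping $wO$ with an outer ball $O'\in\{O_1,O_2\}$. Reflecting a front crossing from left to right gives the same crossing and preserves the orientation of $\Gamma$. So a splitting $w=w_1w_2$ gives a convex bridge sphere with inside $w_2O$ and outside $w_1^{\rm rev}O'$.

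Call $O'wO$ *standard* if its first run is odd, its run lengths are $a_1,\dots,a_k$, and each cap has parity opposite to the adjacent run. Then $wO$ has slope $[a_1,\dots,a_k]$ and the outer cap has slope $0$. So a standard closed expression represents $K$.

**Existence.** Let $L$ be a non-stabilized representative of $K$. Applying Lemma 7 on both sides of a convex bridge sphere gives $L\cong O'wO$. Choose such a presentation with $w$ shortest.

By Lemma 4, both $wO$ and $w^{\rm rev}O'$ are reduced. By the choice of $w$, the relation (R1) shortens neither. Also $w$ has at least two letters, since $K$ is neither the unknot nor the unlink. So all runs have length at least two. After reversing and renumbering if necessary, the closed expression is standard.

**Equivalence of closed expressions.** Let $\approx$ be generated by (R0), (R2), and (R1) at either end. Starting from a standard closed expression, these relations change the run lengths only by extending the two ends as in Lemma 5. Every splitting of a resulting expression has both halves reduced.

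The proof of Lemma 5 now applies at both ends. It shows that two standard closed expressions are $\approx$-equivalent exactly when their vectors $(m_2,\dots,m_{k-1})$ are related by (M).

**Invariance.** Fix a standard closed expression $C$. Consider convex bridge spheres of its link, each with a numbering and a chosen inside. Call such a sphere *admissible* if its inside and outside are isomorphic to $w_2O$ and $w_1^{\rm rev}O'$, where $O'w_1w_2O\approx C$.

Push an admissible sphere inward across a bypass with block $\beta$. By Theorem 8, the new inside is an expression $E'$ with $\beta E'\sim w_2O$. The new outside is $\beta^{\rm rev}w_1^{\rm rev}O'$. So the new sphere is admissible. The same holds for outward pushes. By (F3) and the uniqueness of bridge spheres, every convex two-bridge sphere is admissible for some numbering and some choice of inside.

This has two consequences. First, $C$ is not stabilized. If it were, some convex bridge sphere would have a stabilized side, contradicting Corollary 9.

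Second, suppose that another standard closed expression $C'$ gives an isotopic link. Its bridge sphere is then admissible. Applying Corollary 9 to both sides shows that $C'\approx C$ after a shift of indices and possibly a reversal. The run lengths and parities must match, which leaves two cases.

- Without reversal, the shift is $0$ or $2$. The shift by $2$ replaces each $m_i$ by $a_i-m_i$.
- With reversal, $(a_i)$ is a palindrome and the shift has the parity of $k-1$. Taking the shift $0$ for odd $k$, and $-1$ for even $k$, gives the map in Theorem C. The other shift differs from this one by $2$.

Conversely, all these operations give contactomorphic links, which are isotopic by (F5). This proves the bijection.

**Maximal $tb$.** Suppose $K$ is a knot, and orient it. On each sphere between letters, two strands point inward and two point outward. Up to overall reversal, this is recorded by saying which gaps between marked points have parallel neighbours: the odd gaps, the even gaps, or none.

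Given the record, both the sign of a letter as a crossing and its effect on the record depend only on its parity. Compatibility with the caps also depends only on parities. For a knot there is just one compatible sequence of records. So the writhe of the diagram of $w$ on $\Gamma\times[0,1]$ depends only on $(a_i)$.

Along $w$, the contact framing is the blackboard framing of this diagram, and the caps contribute constants. Hence all standard closed expressions have the same $tb$. A representative of maximal $tb$ is not stabilized, so it is among them. They therefore all have maximal $tb$. ∎
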